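\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\title{Dynamic Exact Distance Oracles for Planar Graphs\\ with an Almost Optimal Trade-off for Every Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Fakcharoenphol and Rao [FOCS'01] showed how to maintain exact distances in a planar graph with $\tO(n^{2/3})$ time per weight update and per query. Abboud and Dahlgaard [FOCS'16] showed that, under the OMv conjecture, the product of the two times must be $n^{1-o(1)}$. Online oracles were known to meet this bound only when one of the two operations takes almost linear time.

We meet it along the whole curve for undirected planar graphs with polynomially bounded weights. For every $q\in[1,n]$ and every fixed $\eps>0$, we obtain amortized update time $O(n^{1+\eps}/q)$ and amortized query time $O(qn^{\eps})$. We also maintain the distances from one source, or from $\sqrt n$ sources on a face, to all vertices with $O(n^{1/2+\eps})$ update time and $O(n^\eps)$ query time. The main tool is a cache of approximate distance patterns, kept at all precisions, from which exact distances are recovered.
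\end{abstract}

\section{Introduction}

A distance oracle is a data structure that reports the distance between two given vertices. For static planar graphs, such oracles are well understood. Thorup~\cite{Tho} and Klein~\cite{K02} constructed $(1+\eps)$-approximate oracles of near-linear size, and Le~\cite{Le} made their dependency on $1/\eps$ subpolynomial. Exact oracles now achieve almost linear space and construction time with polylogarithmic query time~\cite{CGL,MP}.

Much less is known when the edge weights change, as travel times do in a road network. The oracles of Fakcharoenphol and Rao~\cite{FR} and Klein~\cite{K05} have update time $\tO(r)$ and query time $\tO(n/\sqrt r)$, which balance at $\tO(n^{2/3})$. Abboud and Dahlgaard~\cite{AD} proved that the product of the update and query times cannot be $n^{1-\Omega(1)}$, even for undirected graphs. They state this under the APSP conjecture, whose refutation was recently announced~\cite{AV}, and note that it also holds under the online matrix-vector (OMv) conjecture~\cite{HKNS}. Das, Probst Gutenberg, and Wulff-Nilsen~\cite{DPW} matched the bound for query times of at least $\sqrt n$, provided that the updates are known in advance or only decrease weights. They posed the online problem, which has remained open for undirected graphs as well~\cite{KW}.

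Fast queries are a separate difficulty. All of the dynamic oracles above answer a query by searching a graph with $\Omega(\sqrt n)$ vertices. To avoid the search, Charalampopoulos and Karczmarz~\cite{CK} fixed the source and obtained polylogarithmic query time with $\tO(n^{4/5})$ update time. Faster Voronoi diagram constructions~\cite{BGM} bring this approach to $\tO(n^{2/3})$, while the lower bound is $n^{1/2-o(1)}$~\cite{AD}. See Table~\ref{tab}.

\begin{table}[h]\centering
\begin{tabular}{|l|l|l|l|}\hline
Queries & Update time & Query time & Reference\\\hline
all pairs & $\tO(r)$ & $\tO(n/\sqrt r)$ & \cite{FR,K05}\\
all pairs, offline, $q\ge\sqrt n$ & $\tO(n/q)$ & $\tO(q)$ & \cite{DPW}\\
all pairs, $1\le q\le n$ & $O(n^{1+\eps}/q)$ & $O(qn^\eps)$ & Theorem~\ref{main}\\\hline
single source & $\tO(n^{4/5})$ & $\tO(1)$ & \cite{CK}\\
single source & $\tO(n^{2/3})$ & $\tO(1)$ & \cite{CK} with \cite{BGM}\\
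$\sqrt n$ sources on a face & $O(n^{1/2+\eps})$ & $O(n^\eps)$ & Theorem~\ref{mssp}\\\hline
\end{tabular}
\caption{Exact distances in undirected planar graphs under weight updates.}\label{tab}
\end{table}

We close both gaps up to a factor $n^\eps$. Throughout, $G$ is an undirected $n$-vertex plane graph with weights in $\{0,1,\dots,n^{O(1)}\}\cup\{\infty\}$, and an update changes one weight arbitrarily. Our oracles are online and are correct with high probability against an adaptive adversary.

\begin{theorem}\label{main}
For every fixed $\eps>0$ and every $q\in[1,n]$, there is an exact distance oracle for $G$ with $O(n^{1+\eps})$ construction time, $O(n^{1+\eps}/q)$ amortized update time, and $O(qn^\eps)$ amortized query time.
\end{theorem}

\begin{theorem}\label{mssp}
Fix $\eps>0$ and at most $\sqrt n$ sources on one face of $G$. There is an oracle that returns the exact distance from any source to any vertex in $O(n^\eps)$ amortized time, with $O(n^{1+\eps})$ construction time and $O(n^{1/2+\eps})$ amortized update time.
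\end{theorem}

Under OMv, the exponents in Theorem~\ref{main} are optimal for every $q$, and the update exponent in Theorem~\ref{mssp} is optimal already for one source. We are not aware of an earlier oracle, even an offline one, with query time $n^{1/2-\Omega(1)}$ and truly sublinear update time for all pairs. Our proofs use that $G$ is undirected, and we leave the directed case open.

\subsection{Previous and Our Techniques}

The basic task is to minimize $d(s,x)+d(x,y)$ over the vertices $x$ of a separator. Exact static oracles store a Voronoi diagram for each $s$~\cite{Cab,CGL}. One update can change all of these diagrams completely.

Approximate oracles offer something more stable. Building on~\cite{LP,FMW}, Le~\cite{Le} rounds the distance vectors from $s$ and $y$ to the separator into \emph{approximate patterns}, and tabulates the answer for every pair of patterns. Such a table does not depend on which vertices produced the patterns. However, at the precision needed for exact answers it is far too large.

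We use patterns for the blocks of a hierarchy on the separator, and add three ideas.
\begin{enumerate}
\item After a block is trimmed suitably, a pair of patterns is determined, for our purposes, by just two numbers.
\item A block that loses by a margin $\lambda$ only has to be evaluated with error proportional to $\lambda$. We fill the tables lazily, at all precisions, and eliminate blocks as the precision increases.
\item An update invalidates many table entries, but few of them are requested again. If many nearby blocks are almost optimal, then either their position is determined by the source and the updated edges, or one of their patterns is close to the pattern of an updated edge.
\end{enumerate}

Some supporting ideas are borrowed. Storing shortest paths by halving an interval of a face follows~\cite{DKPW}. Removing all edges updated during a time interval is the device of offline algorithms such as~\cite{DPW}, though we use it only in the analysis. Counting inside a closed walk by a discrete Green's formula follows~\cite{Cab}. Locating a vertex among noncrossing chords, and recursing on a few levels of pieces and their complements, follow~\cite{CGL}.

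\subsection{Related Work}

For fixed $\eps$, Filtser, Goranci, Patel, and Probst Gutenberg~\cite{FGPP} maintain $(1+\eps)$-approximate distances in undirected planar graphs in subpolynomial time. Karczmarz and W{\l}odarczyk~\cite{KW} recently improved the exponent $2/3$ for planar reachability under updates that may change the embedding. As in~\cite{FR,DPW}, our embedding is fixed.

\section{Preliminaries}

\paragraph{Normal form.} By standard transformations, $G$ is connected and has maximum degree three, every original vertex is represented by a leaf, and $\infty$ is a large integer. Replace each edge $uv$ by a path $u,x,x',v$. We call $x,x'$ \emph{ports}, $xx'$ a \emph{link}, and the other two edges \emph{stubs}. An update changes the weight of a stub.

We scale the weights and perturb them randomly~\cite{MVV}. With high probability, shortest paths are then unique at all times in all subgraphs that we use. Exact answers reveal nothing about the random bits, so adaptivity is harmless. All lengths are positive integers below a power of two $\Delta=n^{O(1)}$.

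\paragraph{Pieces.} A \emph{piece} is a connected set of vertices together with their stubs and the links between them. A port whose link is absent is \emph{open}, and a face containing an open port is a \emph{hole}. A \emph{rail} is a simple curve in a face that passes through a sequence of leaves in their order around that face.

\begin{lemma}\label{dec}
Suppose $G$ has at most $\sqrt n$ open ports, all on one face. In $\tO(n)$ time we can recursively split $G$ into two pieces, down to single vertices, with depth $O(\log n)$. Every piece has $O(1)$ holes. If $k_R$ is the number of open ports of $R$, then $\sum k_R^2=O(n)$ on every level.
\end{lemma}
\begin{proof}
Consider a piece with $r$ vertices, weighted so that each vertex has a small constant fraction of the weight at most. Either a bridge leaves at most $3/4$ of the weight on each side, or there is a central $2$-connected block. In the second case, Miller's cycle separator theorem~\cite{Mil}, applied to the dual of that block, gives such a split with $O(\sqrt r)$ links and both sides connected.

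We balance vertices, open ports, and holes in turn, representing each hole by one port. A split adds at most one hole to each side, so the number of holes stays bounded. Balancing ports multiplies $k_R^2$ by at most $0.7$, summed over the two children, and the other splits by at most $1.1$. Each split also adds $O(r)$.
\end{proof}

\begin{lemma}[\cite{FR,KMNS}]\label{fr}
Suppose a digraph is a union of complete bipartite graphs with nonnegative Monge weight matrices, whose sides have total size $M$ and whose entries are accessible in $\tO(1)$ time. Then single-source distances can be computed in $\tO(M)$ time.
\end{lemma}

We call a function on a cycle \emph{unimodal} if it rises once and falls once, not necessarily strictly. For any two vertices $y,y'$, the function $x\mapsto d(x,y)-d(x,y')$ is unimodal around a face. Indeed, its sublevel and superlevel sets are joined to $y$ and $y'$ by disjoint trees.

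\paragraph{Drawing paths.} Shortest paths may overlap, so we fix a drawing that separates them. Thicken the graph to a surface with one cell per vertex, with the tip of each leaf on the boundary. Give it a hyperbolic metric in which the cells and the boundary are convex. Draw a path between two leaves as the geodesic that follows it. Two facts result.
\begin{itemize}
\item A drawn path visits the cells of its vertices in order. Hence two drawn paths that meet share a vertex.
\item Two distinct shortest paths under the same weights meet at most once, at a crossing or a common end. This holds because their intersection in the graph is connected.
\end{itemize}

\paragraph{Epochs.} We rebuild everything after each \emph{phase} of $n$ operations. Let $L$ be a large constant and $B=\lceil (n+1)^{1/L}\rceil$. The times of a phase are the states between updates. For $0\le j\le L$, we cut them into aligned \emph{epochs} of $B^j$ times. Thus $L+1$ nested epochs are current at any time, and no update occurs inside an epoch of level $0$.

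\paragraph{Representing walks.} We store walks as persistent balanced trees with fingerprints. These support joining, splitting, reversal, and finding where two walks diverge in $\tO(1)$ time. In particular, we can tell on which side one drawn walk leaves another, by cancelling any backtracking and inspecting the first divergence. Tree nodes record their length and the last update time of their edges. When an edge is updated, we mark all nodes containing it as \emph{dead}, which is paid for by their creation. The other stored walks are \emph{alive}.

\paragraph{Winding sums.} Put a \emph{marker} point on each side of every edge, just outside the thickened graph. Fix a piece and a spanning tree of it, and close a walk by a tree path. Its \emph{winding sums} are:
\begin{itemize}
\item the sum of its winding numbers around all markers of the piece;
\item for each current epoch, the same sum with each marker weighted by the number of updates to its edge so far in that epoch;
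\item its winding number around each hole.
\end{itemize}
These sums are additive along walks. Consider a region bounded by a simple closed curve of known orientation, with some marker outside. The sign of the first sum tells whether the region contains the point at infinity. If it does not, the other sums tell whether it contains a marker of an edge updated in a given current epoch.

All walks returned below come with their winding sums. Stored sums carry a time stamp, and count as zero for epochs that began later.

\section{Shortest Paths Across a Separator}

Let $K$ be a subgraph of the piece whose winding sums we use. Let $\mathbb D$ be a closed disc whose boundary meets $K$ in a set $X$ of $m$ ports, each with one edge inside and one outside. The part $H$ of $K$ outside $\mathbb D$ is connected, and we thicken it separately from the inside. The \emph{sources} are a set $S$ of leaves on a rail, which lies entirely inside or entirely outside $\mathbb D$. A \emph{target} is any leaf $y\notin X$ of $H$.

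Write $d$ for distances in $K$. Let $P(s,x)$ be the shortest path in $K$, with length $f(s,x)$. Let $Q(x,y)$ be the shortest path in $H$, with length $g(x,y)$. A \emph{lookup} returns a path $P(s,x)$ with $x\in X$, a path $Q$ between two ports of $X$, or a path $Q$ from a port or source to the current target.

\begin{theorem}\label{core}
Fix $\eta>0$. In a phase with $U$ updates, $N$ queries for a shortest source-to-target path in $K$ can be answered with total time and total number of lookups
\[O\big(n^\eta\,(N+m|S|+(U+1)(m+|S|))\big).\]
\end{theorem}

Sections~\ref{s31} and~\ref{s32} develop the patterns. Section~\ref{s33} gives the construction, and Section~\ref{s34} analyzes it.

\subsection{Visible Ports and Lenses}\label{s31}

Cut the circle $\partial\mathbb D$ at one point, so that $X$ is ordered from left to right. Fix a time, a source $s$, and a target $y$. The paths $P(s,x)$, drawn from port to port, form a plane tree. Its arcs in $H$ are \emph{hops}, each directed from a \emph{tail} to a \emph{head}. Let $W(x)$ be $P(s,x)$ followed by $Q(x,y)$, and let $v(x)$ be its length.

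A port $x$ is \emph{visible} if no hop crosses $Q(x,y)$, and \emph{hidden} otherwise. The last port on the shortest $s$-to-$y$ path is visible. So $D=d(s,y)$ is the minimum of $v$ over visible ports, unless $Q(s,y)$ is shorter.

An arc between two ports \emph{spans} the ports strictly between its ends. Its \emph{pocket} is the region outside $\mathbb D$ between it and that interval of the circle. The \emph{wedge} over an interval $[x_1,x_2]$ is the region outside $\mathbb D$ bounded by the interval, $Q(x_1,y)$, and $Q(x_2,y)$. The wedge is \emph{proper} if it does not contain the source rail and its paths $Q(x,y)$ leave $y$ in the order of their ports. The latter means that the wedge is a thin strip along the common final part of these paths.

Let $\sigma$ be an interval with at least two visible ports. The first and last of them, $x_1$ and $x_2$, are its \emph{delimiters}, and $[x_1,x_2]$ is its \emph{range}. After their common beginning, $W(x_1)$ and $W(x_2)$ bound the \emph{lens} of $\sigma$, which we take on the side of the wedge at $y$. We call $\sigma$ \emph{regular} if the wedge over $\sigma$ is proper and its lens contains neither the source rail nor infinity.

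Disjoint intervals have wedges and lenses with disjoint interiors, so at most four of them are irregular. A subinterval of a regular interval is regular if it has two visible ports. Regularity can be tested with $O(1)$ side tests and the winding sums. In particular, the source rail is outside the lens exactly when $W(x_1)$ leaves $W(x_2)$ on the left.

\begin{lemma}\label{basic}
Let $\sigma$ be regular.
\begin{enumerate}
\item A hop that enters the wedge over the range lies in it and has both ends in the range. A port of the range is hidden exactly when such a hop spans it. The outermost hop spanning $x$ has visible ends, and its tail $a$ satisfies $v(a)\le v(x)$.
\item For visible $x$ in the range, $W(x)$ follows the common beginning of $W(x_1)$ and $W(x_2)$, and then stays in the closed lens.
\item An edge on both $P(s,x_1)$ and $P(s,x_2)$ is on $P(s,x)$ for all visible $x$ in the range, with at most one exception.
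\end{enumerate}
\end{lemma}
\begin{proof}
(1) Hops cross neither each other nor the sides of the wedge, and $s$ is outside the wedge. For the inequality, follow the tree to the crossing of the hop with $Q(x,y)$, and continue to $y$.

(2) The tree and the paths $Q(x,y)$ of the visible ports form a plane graph, and $s$ is not inside the lens.

(3) Let $a$ be the tail of the tree arc containing the edge. If both paths use the same arc, apply (2). Otherwise their two arcs bound a strip of the thickened graph from $a$ to the edge. The lens lies on the side of this strip, since the other side leads to the source rail. By (2), every $P(s,x)$ with $x\ne a$ runs along the strip.
\end{proof}

The outermost hops, joined by the intervals of the circle between them, form the \emph{front} of $\sigma$.

\begin{lemma}\label{vis}
After $\tO(m)$ time and lookups per update, the nearest visible port on either side of a given port can be found with $\tO(1)$ time and lookups, for any $s$ and $y$.
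\end{lemma}
\begin{proof}
Fix a port $z$. As $s$ moves along its rail, $P(s,z)$ turns monotonically around $z$ in the order given by side tests. Hence the sources for which the hop into $z$ has its tail in a given interval of ports form $O(1)$ intervals. So do those for which the tail is $s$. We find these intervals by binary search and store them in range trees. For any $s$, we can then binary search among the hops with tail $s$, or among the nested hops joining the two halves of a dyadic interval of $X$.

A hop between two ports hides $x$ when it separates $x$ from $y$. Its dyadic interval then either contains $x$, or has $y$ in the pocket of the path $Q$ joining its ends. Such pockets are disjoint for disjoint intervals, so a descent finds $O(\log m)$ candidate intervals. Binary searches in them give the separating hop nearest to $y$. Its ends are not hidden by any hop between two ports.

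A hop with tail $s$ hides the ports between its head and the position of $s$ in the cyclic order around $y$. The direction is determined by a side test at the head, and it switches once along these hops. So together they hide one cyclic interval, found by binary search. Jumping over the two kinds of intervals $O(1)$ times gives the answer.
\end{proof}

\subsection{Approximate Patterns}\label{s32}

The \emph{pattern} of a regular interval is the pair
\[\phi=f(s,x_2)-f(s,x_1),\qquad \psi=g(x_2,y)-g(x_1,y).\]
Its \emph{$\delta$-approximate pattern} is $(\lfloor\phi/\delta\rfloor,\lfloor\psi/\delta\rfloor)$.

We use the following parity observation twice.
\begin{itemize}
\item[$(*)$] Consider a path from a source to a port strictly inside an interval, avoiding the ends of the interval. The parity with which it crosses the two sides of a proper wedge over the interval is the same for all such wedges.
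\end{itemize}
To see this, close each wedge by the same curve just inside $\mathbb D$. The path enters each resulting region from outside.

\begin{lemma}\label{transfer}
Let $\sigma$ be regular, with the same delimiters, for $(s,y)$ at time $t$ and for $(s',y')$ at time $t'$. Primes refer to the second setting. Let $x\in\sigma$ be visible in the first setting. Suppose that $W(x)$, $W'(x_1)$, and $W'(x_2)$ have the same edge weights at both times. Suppose also that $y$ is not inside the second wedge over the range. Then some $x^*$ visible in the second setting satisfies
\[v'(x^*)-v'(x_1)\le v(x)-v(x_1)+|\phi-\phi'|+|\psi-\psi'|.\]
Moreover, $x^*$ is $x$ or a nearest visible port on one side of $x$.
\end{lemma}
\begin{proof}
We may assume $x_1<x<x_2$. The path $Q(x,y)$ starts in the second wedge. Let $p$ be its first point on a side $Q'(x_i,y')$.

We claim that the part of $W(x)$ before $p$ meets some $P'(s',x_j)$ at a point $z$. Suppose $P(s,x)$ meets neither of these two paths. It does not cross the sides of the first wedge, so by $(*)$ it crosses those of the second an even number of times. Hence $x$ is outside the second lens. But $Q(x,y)$ reaches $p$ from inside that lens. So before $p$ it crosses some hop of these two paths an odd number of times, and this hop spans $x$. Take $z$ on this hop.

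Consider the walk that follows $P'(s',x_j)$ to $z$, then $W(x)$ to $p$, and then $Q'(x_i,y')$. The unused parts of these three walks form a walk from $s$ to $x_j$, and a walk in $H$ from $x_i$ to $y$. Therefore our walk has length at most
\[v(x)+\big(f'(s',x_j)-f(s,x_j)\big)+\big(g'(x_i,y')-g(x_i,y)\big).\]
Its last port is $x$ or the tail of a hop spanning $x$. Now apply Lemma~\ref{basic}(1).
\end{proof}

Two targets are \emph{nested} over a range if one of them is inside the other's wedge.

\begin{lemma}\label{nest}
Given the four sides of two proper wedges over the same range, all shortest under common weights, we can test in $\tO(1)$ time whether the targets are nested.
\end{lemma}
\begin{proof}
Assume $y\ne y'$. If the paths to $y'$ leave those to $y$ on different sides at $x_1$ and $x_2$, then one wedge contains the other. Otherwise, say both leave on the left. Exactly one pair of sides then crosses.

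If $Q(x_2,y')$ crosses $Q(x_1,y)$, the targets are not nested, and exchanging suffixes gives $\psi\le\psi'$. If $Q(x_1,y')$ crosses $Q(x_2,y)$, they are nested and $\psi\ge\psi'$. Equality in the last case would force all four paths to merge at one vertex. Beyond it both wedges are thin strips, so neither could contain the other target. Thus comparing $\psi$ with $\psi'$ decides.
\end{proof}

\subsection{The Construction}\label{s33}

Build a $b$-ary tree of intervals of $X$, called \emph{blocks}, of constant height $h$, where $b=\lceil n^{1/h}\rceil$. An edge \emph{hits} a regular block if it lies on $W(x_1)$ or $W(x_2)$, or has a marker in the lens. By Lemma~\ref{basic}(2), an edge hits the block whenever it lies on $W(x)$ for a visible $x$ in the block, or hits a descendant. The block is \emph{fresh} in a current epoch if no edge hitting it has been updated so far in that epoch. Winding sums and time stamps decide this.

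Each current epoch has a dictionary, initially empty. A \emph{key} consists of a precision $\delta$ and three sibling blocks, each with its delimiters and its $\delta$-approximate pattern. The \emph{entry} stores, for each of the three blocks, a visible port $x$ and the walks $W(x_1),W(x_2),W(x)$. It is alive if all nine walks are.

\medskip\noindent
\textsc{Race}$(\sigma,\delta)$. The candidates are the children of $\sigma$ that have a visible port. At the root, $Q(s,y)$ is a further candidate if $s\in H$. Run the following round for $\delta'=\Delta,\Delta/2,\dots,\delta$, skipping rounds already run during this query.
\begin{enumerate}
\item Choose a port in each remaining child $c$.
\begin{itemize}
\item If $c$ has only one visible port, choose it.
\item Otherwise try every triple of remaining regular children containing $c$, and every epoch in which all three are fresh. Look under their key for an alive entry whose target is not nested with $y$ over the range of $c$. If there is one, choose the best visible port among its stored port for $c$ and the nearest visible ports of $c$ on either side.
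\item If there is none, call \textsc{Race}$(c,\delta')$. We say that $c$ is \emph{expanded}.
\end{itemize}
\item Consider every triple of regular children expanded in this round, and every epoch in which all three are fresh. Store their entry, unless their key already holds an alive one.
\item Discard the candidates whose value exceeds the best value by more than $4h\delta'$.
\end{enumerate}
Return the best candidate.

\medskip
A query runs \textsc{Race} at the root with a power of two $\delta<1/(4h)$. A round takes $\tO(b^3)$ time and lookups, apart from recursive calls.

\paragraph{Correctness.} Let $Z(c)$ be the minimum of $v$ over the visible ports of $c$, and call a port attaining it the \emph{winner} of $c$. We claim that the port chosen for a block of height $i$ in round $\delta$ has value at most $Z(c)+4i\delta$.

By induction, an expansion has error at most $4(i-1)\delta$, and the best child is never discarded. Now suppose that an entry is used. The stored walks are alive and the block is fresh, so all walks involved have the same weights at both times. In particular, they are all shortest when each edge gets the larger of its two weights, so Lemma~\ref{nest} applies. Apply Lemma~\ref{transfer} twice: to the current winner, and in the opposite direction to the stored port. Each application adds at most $2\delta$, which proves the claim. Since lengths are integers, the query is answered exactly.

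\paragraph{Two consequences.} The \emph{precision} $\delta(u)$ of an expanded block $u$ is the smallest $\delta$ at which it is expanded. It is at least the precision of its parent. A child entering round $\delta$ survived round $2\delta$, so its value of $Z$ exceeds its parent's by at most $16h\delta$. Hence
\begin{equation}\label{tight}
Z(u)\le D+\lambda(u),\qquad\text{where }\lambda(u)=16h^2\delta(u).
\end{equation}

Second, two targets are nested over at most two of any three disjoint ranges. So if three fresh siblings are all expanded, their key held no alive entry. Suppose also that no edge hitting them is updated during an epoch $\tau$. Then their new entry survives until $\tau$ ends. Consequently:
\begin{itemize}
\item[$(\dagger)$] For each key and epoch $\tau$, at most once are three siblings with that key all expanded while no edge hitting them is updated anywhere in $\tau$.
\end{itemize}

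\subsection{Running Time Analysis}\label{s34}

An \emph{occurrence} is a regular block expanded during a query, together with the time, source, and target of the query. Only $O(h)$ irregular blocks are expanded per query, so it suffices to count occurrences. The \emph{age} of an occurrence is the largest epoch containing its time in which no edge hitting it is updated. This depends on the future and is used only in the analysis. The age of an ancestor is contained in the age of its descendant.

Let $\rho$ be $2^{42}+6$ plus ten times the number of possible precisions. We use the following terms.
\begin{itemize}
\item An occurrence is \emph{heavy} if it has ten expanded children of the same precision. Having $\rho$ expanded children suffices.
\item It is \emph{flanked} in an ancestor if the ancestor has visible ports on both sides of it.
\item An occurrence $u$ is \emph{deep} if it has ancestors $u_1,u_2,u_3$ of its own age, with each of $u,u_1,u_2$ flanked in the next.
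\item A \emph{cluster} is a deep occurrence with $\rho$ \emph{members}. These are heavy descendants lying in distinct children, with the age of the cluster and a common precision.
\end{itemize}

\begin{lemma}\label{clusters}
A query with $N_0$ occurrences has at least $N_0/\Gamma-1$ clusters with disjoint blocks, where $\Gamma=\tO(b^{O(L)})$.
\end{lemma}
\begin{proof}
The occurrences form $O(bh)$ subtrees. Take the largest, and let $A_0$ be its largest class with a common height, precision, and age. Given $A_i$, let $A'$ consist of the nodes with at least $\rho$ children whose subtrees meet $A_i$. Removing $A'$ shows that $|A_i|\le\rho^h(1+b|A'|)$. Let $A_{i+1}$ be the largest such class in $A'$.

The age level does not increase with $i$. So for some $1\le i\le5(L+1)$, the sets $A_i,\dots,A_{i+4}$ have the same age, unless one of them is empty. From each node of $A_{i+4}$, descend three times to a descendant in the preceding set that lies under neither the first nor the last of the $\rho$ children. This reaches a cluster in $A_{i+1}$ with members in $A_i$.
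\end{proof}

Fix an epoch $\tau$. From now on, all occurrences have age $\tau$, apart from their children, whose ages contain $\tau$. We give every edge its maximum weight during $\tau$, breaking ties by an infinitesimal perturbation. The paths $P(s,x)$ and $Q(x,y)$ of the visible ports of an occurrence remain shortest. Since $D$ can only grow, \eqref{tight} still holds. Wedges inside a range remain proper. Visibility always refers to the time of the occurrence.

\subsubsection{Counting Delimiters}

\begin{lemma}\label{delim}
Fix a block $\sigma$, three of its children, and ancestor blocks $\sigma_1,\sigma_2$. Consider the deep occurrences of $\sigma$ with $u_1,u_2$ at $\sigma_1,\sigma_2$ in which these children have delimiters. The six delimiters take $O(|\sigma|)$ values in total, and one value for each source.
\end{lemma}
\begin{proof}
Take two such occurrences, with sources $s$ and $s'$. For each, consider only the tree paths to the visible ports of its $u_3$. A \emph{witness} is a port $x\in\sigma$ that is visible in one occurrence and spanned in the other by an outermost hop $J$. The ends of $J$ lie in $\sigma_1$. The witness is \emph{positive} if $J$ belongs to $s'$ and runs to the right, or belongs to $s$ and runs to the left. Otherwise it is negative. We show that all witnesses have the same sign.

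Follow $J$ from above $x$ until it meets the other front, at a point $z$. This happens at the head of $J$ at the latest. The tree paths from $s$ and $s'$ to $z$ meet only at $z$. Otherwise uniqueness would give them the same last hop, and that hop spans $x$. In particular, $s\ne s'$. Together with the source rail between $s$ and $s'$, the two paths form a simple closed curve $C$. Orient $C$ from $s'$ to $z$. The sign of the witness says on which side of $C$ the outer side of $J$ lies.

Let $\bar z,\bar C$ come from a second witness. The points outside $\mathbb D$ and outside the pockets of both fronts form one cell of an arrangement of pseudo-chords. Follow its boundary from $z$ to $\bar z$. This uses only the circle and hops with ends in $\sigma_2$. A hop crossing one of those has an end in $\sigma_2$, and so stays behind its own front. Hence one point $\zeta$ of the cell lies on the outer side for both witnesses.

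Modulo two, $C+\bar C$ is a sum of three closed curves. For each source, there is the curve formed by its paths to $z$ and $\bar z$ and its own front between them. By regularity, it does not separate $\zeta$ from the source rail. The third curve consists of the two fronts and encloses only parts of pockets. Therefore $\zeta$ lies on the same side of the rail segment in $C$ as in $\bar C$, and the signs agree.

Finally, classify occurrences by the directions of the outermost hops hiding the six ends of the three children. There are $O(1)$ classes. Within a class, any difference in one delimiter gives a witness whose sign is determined by the sign of the difference. So the $6$-tuples of a class form a chain that is monotone in every coordinate, and such a chain has length $O(|\sigma|)$. For equal sources there is no witness, so the tuples are equal.
\end{proof}

\subsubsection{Counting Patterns}

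Suppose for now that $\tau$ is not the whole phase. Let $E$ be the set of edges updated in the parent epoch of $\tau$. Every occurrence is hit by an edge of $E$. We regard each marker of $E$ as a leaf, attached within its face. Let $E^*$ consist of these markers and the ends of the edges in $E$.

We will define, for each source $s$, a set $\mathcal A(s)$ of $\tO(|E|)$ blocks. A heavy, deep occurrence $u$, with $\lambda=\lambda(u)$, is \emph{charged} if one of the following holds.
\begin{itemize}
\item[(a)] Its block belongs to $\mathcal A(s)$.
\item[(b)] There are $e\in E^*$ and a number $\kappa$ such that $\kappa\le d(e,x)-f(s,x)\le\kappa+\lambda$ for all visible $x$ in its range, with at most one exception. Moreover, $d(e,x)+g(x,y)\ge D+\kappa$ for all $x$ in its range.
\item[(c)] For some $e\in E^*$ in $H$, the function $g(\cdot,y)-g(\cdot,e)$ varies by at most $\lambda$ on its block.
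\end{itemize}

\begin{lemma}\label{keys}
There are $\tO(b^{10}(m+|S|)|E|)$ charged occurrences.
\end{lemma}
\begin{proof}
Group the occurrences by their block $\sigma$, the blocks $\sigma_1,\sigma_2$, and the ten children with their precision $\delta$. In case (a) also fix $s$, and in the other cases fix $e$. Now put $\lambda=16h^2\delta$, which is at least $\lambda(u)$. We show that in each occurrence, some three of the children have patterns within $O(\lambda)$ of values determined by the group and their delimiters. Since $\lambda=O(\delta)$, this leaves $O(1)$ keys per tuple of delimiters. Lemma~\ref{delim} and $(\dagger)$ then give the bound.

\emph{Cases (a) and (b).} The inequalities of (b) hold in case (a) with $e=s$ and $\kappa=0$. Fix seven children among the inner eight that avoid the exceptional port. Their values $\phi$ are within $\lambda$ of $d(e,x_2)-d(e,x_1)$.

Let $F(x)=d(e,x)+g(x,y)-D-\kappa$. It is nonnegative on these children, and at most $2\lambda$ at each of their winners. Let $F_0$ be the same function for the first occurrence in the group. Then $F-F_0$ is unimodal around $X$. The set where it exceeds $2\lambda$ is a cyclic interval containing none of the seven children entirely, so it meets at most two of them. The same holds for the set where it is below $-2\lambda$. On the three remaining children, $\psi$ is within $4\lambda$ of its value for the first occurrence's target.

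\emph{Case (c).} Here $\psi$ is within $\lambda$ of $g(x_2,e)-g(x_1,e)$. For two occurrences in the group, $g(\cdot,y)-g(\cdot,y')$ lies in some interval $[c,c+2\lambda]$ on $\sigma$.

Let $x$ be a delimiter of an inner child in both, and let $w_1,w_2$ be the winners of the outer two children in the first. The path $P(s',x)$ meets $P(s,w_i)$ or $Q(w_i,y')$ for some $i$. Indeed, it must enter the lens bounded by $W(w_1)$ and $W(w_2)$, and $(*)$ lets us replace $y$ by $y'$. Exchanging at the meeting point gives
\[f(s,x)+D'\le f(s',x)+f(s,w_i)+g(w_i,y')\le f(s',x)+D+\lambda-c.\]
The symmetric inequality confines $f(s,x)-f(s',x)$ to an interval of length $4\lambda$ that does not depend on $x$. So $|\phi-\phi'|\le4\lambda$.
\end{proof}

\subsubsection{Every Cluster Is Charged}

\begin{lemma}\label{charge}
The sets $\mathcal A(s)$ can be chosen so that every cluster is charged or has a charged member.
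\end{lemma}
\begin{proof}
Let $u$ be a cluster with members $p_1,\dots,p_\rho$ from left to right, and let $\lambda=\lambda(p_1)$. All members but the first and last are deep. Each member $p_i$ with $4\le i\le\rho-3$ is hit by an edge of $E$. We distinguish three cases.

\medskip\noindent\emph{Case 1: for one of these members, some $e\in E^*$ lies in the closed wedge over its range.}
Let $G_e(x)=g(x,e)-g(x,y)$. A path from any port outside the range to $e$ meets a side of the wedge. By an exchange, $G_e$ attains its minimum in the range of $p_i$.

Let $x^*$ minimize $f(s,x)+g(x,e)$ over $X$, and put the $h+1$ blocks containing $x^*$ into $\mathcal A(s)$. If $u$ contains $x^*$, then (a) holds. Otherwise, by unimodality, $G_e$ is nondecreasing along one of the two arcs from its minimum to $x^*$. Say this arc passes $p_{i+1}$ and $p_{i+2}$. For the winner $w$ of $p_{i+1}$,
\[G_e(x^*)\le G_e(w)+v(w)-v(x^*)\le G_e(w)+\lambda.\]
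So $G_e$ varies by at most $\lambda$ on $p_{i+2}$, which satisfies (c).

\medskip\noindent\emph{Case 2: for one of these members, an edge of $E$ lies on both $P(s,x_1)$ and $P(s,x_2)$.}
Let $e$ be an end of that edge. By Lemma~\ref{basic}(3), the member satisfies (b) with $\kappa=-d(s,e)$.

\medskip\noindent\emph{Case 3: neither case applies.}
Then each of these members has a marker of $E$ in its lens and outside its wedge. Thus the marker is behind the front.

Consider the drawn tree of shortest paths from $s$ to all ports and all markers of $E$, and its Euler tour from left to right. Give each visible port $x$ the position at which $Q(x,y)$ leaves the tree. Let $\Phi$ be a curve running just outside the front of $u$.

Suppose that a hop to a port crosses $\Phi$. It cannot cross the front. It cannot end at a visible port either, because their tree paths are unchanged. So it starts at a visible port and leaves the wedge of $u$ on the left or on the right. We say that the ports below this hop in the tree \emph{exit} $u$ in that direction. In the tour, all left exits precede all right exits. Likewise, no arc crosses $\Phi$ inward. Hence each member's marker has its position between those of the member's delimiters.

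Build a balanced binary tree on the markers in tour order, and consider the at least $2^{42}$ markers of the members. Descend, always toward the side holding more of them. This passes at least $42$ sibling subtrees that each contain one. The leaf reached and the heights of $42$ such subtrees form the \emph{signature} of $u$. A signature determines $42$ disjoint intervals of the tour, and there are $\tO(|E|)$ signatures.

We claim the following. If two clusters $u,u'$ in Case~3 have the same source, height, member precision, and signature, but different blocks, then one of them has a member satisfying (b). Given the claim, we add to $\mathcal A(s)$ the blocks of all Case~3 clusters without such a member. This adds $\tO(|E|)$ blocks and proves the lemma.

To prove the claim, note that $\Phi$ and $\Phi'$ are disjoint, since their hops have ends in disjoint intervals. Call a visible port of one cluster \emph{free} if it does not exit the other. Two free ports of $u$ cannot alternate in the tour with two free ports of $u'$. Otherwise $\Phi$ and $\Phi'$ would join alternating positions of the subtree spanned by these four ports, without crossing it or each other.

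So the tour splits into at most six stretches, in each of which all visible ports of one cluster exit the other in one direction. Some stretch contains six of the $42$ intervals, $I_1<\dots<I_6$. Say that the ports of $u'$ there exit $u$ to the right; the other cases are symmetric. Choose:
\begin{itemize}
\item $p'$, a member of $u'$ with its marker in $I_2$;
\item $e$, a marker of a member of $u$ in $I_5$;
\item $w$, the winner of a member of $u$ with its marker in $I_6$.
\end{itemize}
All visible ports of $p'$ lie in the stretch, before the end of $I_3$. Let $J$ be the exit hop of the last of them, and let $a$ be its tail. The member of $u$ containing $e$ lies strictly between $a$ and $w$.

The hop $J$ crosses $Q(w,y)$ at a point $z$. Let $R$ be the region bounded by $W(w)$ and the tree path, both taken up to $z$ from their last common point. Then $e\in R$. The tree path to any visible port $x$ of $p'$ crosses $Q(w,y)$ at or beyond $z$. After that it stays outside $R$, because a hop entering $R$ through $Q(w,y)$ would be trapped below $J$.

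By \eqref{tight}, every prefix of $W(w)$ is within $\lambda$ of shortest. Hence every vertex of $\partial R$ lies on a walk from $s$ to $x$ of length at most $f(s,x)+\lambda$. Let $\kappa$ be the minimum of $d(e,\cdot)-d(s,\cdot)$ on $\partial R$. It follows that $d(e,x)\le f(s,x)+\kappa+\lambda$.

Conversely, a walk from $e$ that meets $\partial R$ and ends at a vertex $x''$ has length at least $\kappa+d(s,x'')$. This gives $d(e,x)\ge f(s,x)+\kappa$ for visible $x$. Finally, a walk from $e$ through any port of the range of $p'$, continued by $Q$ to the target of $u'$, meets the front of $p'$ at a visible port or on a hop. These lie outside $R$, so the walk has length at least $D'+\kappa$. Thus $p'$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
By Lemmas~\ref{keys} and~\ref{charge}, there are $\tO(b^{10}(m+|S|)|E|)$ clusters of age $\tau$ among those supplied by Lemma~\ref{clusters}. Summed over $\tau$, the sizes $|E|$ total at most $BLU$. If $\tau$ is the whole phase, let $\mathcal A(s)$ contain all blocks. The proof of Lemma~\ref{keys} then gives $\tO(b^{10}m|S|)$ clusters.

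By Lemmas~\ref{vis} and~\ref{clusters}, the total cost is
\[\tO\big(b^{O(L)}B\,(N+m|S|+(U+1)(m+|S|))\big).\]
Choose $L$ large in terms of $\eta$, and then $h$ large in terms of $L$.
\end{proof}

\section{Composing Pieces}

A \emph{module} is a piece with $O(1)$ holes and a spanning tree, together with an oracle. The oracle returns the shortest path in the piece from any open port to any leaf. If that leaf is an open port too, the path is read from a table in $\tO(1)$ time.

Let a piece $M$ with $O(1)$ holes be a union of at most $\beta$ modules, its \emph{parts}, which have $k$ open ports in total. We show how to make $M$ a module. Below, $\eta>0$ is an arbitrarily small constant, and $U$ is the number of updates to $M$ in a phase.

The spanning tree of $M$ consists of the trees of the parts and some \emph{tree links}. A closed walk in a part winds equally around all markers in one hole of that part. So the winding sums returned by a part convert to those of $M$ in $O(1)$ time, given the marker weight in each of its holes.

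We maintain the sums of the links between parts, and of the rail segments between consecutive ports, explicitly. Each of these closes a tree path to a curve that encloses an interval of the Euler tour. So each takes $O(1)$ time per update.

\subsection{Tables}

A \emph{table} with root $s$ stores the shortest paths from $s$ to the open ports of a rail, which we split at $s$ if necessary.

\begin{lemma}\label{table}
Tables for a set $S$ of roots and a rail with $k$ ports can be maintained using $O(n^\eta(k|S|+(U+1)(k+|S|)))$ time and requests for single paths. Suppose that the graph is obtained from $H$ by adding $m$ links lying in a disc, and that tables in $H$ are available for $S$ and for the ports of these links. Then $k$ can be replaced by $m$.
\end{lemma}
\begin{proof}
Use dyadic intervals $J$ of the rail, with consecutive intervals sharing an end. The paths from $s$ to the two ends of $J$ part at an \emph{apex}. From there they bound a \emph{triangle} with the rail. The triangles of one level have disjoint interiors. So only $O(\log n)$ triangles contain $s$ or infinity, and we rebuild their nodes after every update. In any other triangle, uniqueness implies that all paths to $J$ pass through the apex and stay in the triangle.

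A node stores the two sides and the winding sums of its triangle. For each half of $J$, it also stores a pointer and the path to that half's apex. A lookup is a descent.

After an update we build the tables top-down. Each epoch has a dictionary of nodes, keyed by $J$ and the two sides. If no edge with a marker in the triangle has been updated so far in some current epoch, we reuse the node stored there. If there is none, we build the node and store it in all such epochs.

For a built node, let $\tau$ be the largest epoch containing the current time in which no such edge is updated. The node is built once in $\tau$. Let $r$ be the end of the last edge before the apex that is updated in $\tau$, or $s$ if there is none. Under the maximum weights of $\tau$, the triangle is that of $(r,J)$.

Each $r\ne s$ accounts for $O(k)$ nodes. If $\tau$ is the whole phase, so does each root. In the remaining case, the triangle contains a marker of an edge updated in the parent epoch. This accounts for $O(\log n)$ nodes per root and edge. Summing over the epochs proves the first bound.

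For the second, suppose both end paths have the same last port $z$ in the disc. Put $z=s$ if neither meets the disc. Unless the triangle contains $s$, infinity, or the disc, we point to the node of $J$ in the table of $z$ in $H$. For a fixed root $r$, the sets of targets with different last ports do not interleave. So the last port changes $O(m)$ times along the rail, and only $\tO(m)$ intervals remain for $r$.
\end{proof}

\begin{lemma}\label{ports}
Let $K$ be a union of parts with $O(1)$ holes that is connected in the spanning tree of $M$. Tables for the paths in $K$ from its open ports to all ports of its parts can be maintained in total time $\beta^{O(1)}n^\eta(k^2+Uk)$.
\end{lemma}
\begin{proof}
Start with the parts and the tree links. Attach an auxiliary open port at both ends of each tree link. A path here is a concatenation of at most $\beta$ paths from the parts, so the first bound of Lemma~\ref{table} gives all tables.

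The missing links form $O(\beta)$ \emph{slits}. A slit is a sequence of links between the same two parts, with nothing else between consecutive links. The two sides of a slit are rails, and each interval of it lies in a thin disc.

We define two mutually recursive procedures. Their call structure does not depend on the weights, and every call keeps its own dictionaries.

\textsc{Solve}$(H,\sigma)$ takes an interval $\sigma$ of a slit and the tables of its ports in $H$. It provides the paths in $H+\sigma$ from these ports to all ports that remain open. For a single link, each path is the better of two lookups. Otherwise, split $\sigma$ into $b$ intervals. For each of them, we add the other $b-1$ and then call \textsc{Solve} on it. By halving the list of intervals recursively, $O(b\log b)$ additions suffice in total.

\textsc{Add}$(H,\sigma')$ updates the tables of the still open ports of $\sigma$ when the interval $\sigma'$ is added. It first calls \textsc{Solve}$(H,\sigma')$. This makes all lookups of Theorem~\ref{core} available for the disc around $\sigma'$. It then builds the new tables by the second bound of Lemma~\ref{table}, answering the requests by Theorem~\ref{core}.

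The recursion has constant depth, and each level multiplies the total length of the intervals by $O(\log b)$. So the sum of $m+|S|$ over all calls is $\tO(b|\sigma|)$. Finally, for each slit, we \textsc{Add} all the other slits while maintaining the tables of all open ports, and then \textsc{Solve} it. Adding the last slit too gives the tables between the open ports of $K$.
\end{proof}

\subsection{Reaching Every Vertex}

\begin{lemma}\label{module}
The piece $M$ can be maintained as a module. In a phase with $N$ queries, the total time and the number of queries to the parts are
\[O\big(n^\eta(N+\beta^{O(1)}(k^2+Uk))\big).\]
\end{lemma}
\begin{proof}
Let the target lie in the part $A$. For a set $J$ of holes of $A$, let $A_J$ be $A$ together with everything of $M$ in those holes. There are $O(1)$ such graphs for each part, and Lemma~\ref{ports} gives their tables.

We first handle a source on a hole $i\notin J$ of $A$, with the path taken in $A_J$. If $J$ is empty, we query $A$. Otherwise choose $j\in J$ and apply Theorem~\ref{core} with $K=A_J$ and $H=A_{J\setminus\{j\}}$. The disc fills the hole $j$, and its boundary passes through the ports of $A$ there. Lookups to the target are queries of the same kind for $J\setminus\{j\}$. All other lookups are table lookups.

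An open port of $M$ lies in some hole $i$ of $A$. Apply Theorem~\ref{core} once more, with $K=M$ and the disc filling $i$. Open ports that belong to $A$ are extended into the disc by a pendant edge. In total we nest $O(1)$ applications, and the bound follows after decreasing $\eta$.
\end{proof}

\section{The Oracles: Proofs of Theorems~\ref{main} and~\ref{mssp}}

Let $\beta=n^\gamma$ for a small constant $\gamma$. Keep only every $\lfloor\log_2\beta\rfloor$-th level of the decomposition in Lemma~\ref{dec}, along with the leaves. The resulting hierarchy has constant depth, and each piece has at most $\beta$ children. Its pieces become modules by Lemma~\ref{module}.

In a collection of modules nested to constant depth, a phase with $N$ queries therefore costs
\begin{equation}\label{total}
n^{O(\eta/\gamma)}\Big(N+\beta^{O(1)}\sum_M(k_M^2+U_Mk_M)\Big).
\end{equation}
Here $k_M$ counts the open ports of the parts of $M$, and $U_M$ counts the updates to $M$. We choose $\gamma$ small in terms of $\eps$, and then $\eta$ small in terms of $\gamma$. In each use below, $\sum_M k_M^2=\beta^{O(1)}\tO(n)$. This bounds the construction time, and it is negligible when spread over a phase of $n$ operations.

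\begin{proof}[Proof of Theorem~\ref{mssp}]
Attach an open port to each source inside the given face, and maintain all pieces as modules. An update belongs to $O(1)$ of them, each with $k_M=O(\beta\sqrt n)$. A query is one query to the root module. The bounds follow from \eqref{total}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first observe that Lemma~\ref{fr} applies to the tables of modules. Take a rail of rows and a rail of columns. For each column $y$, cover the rows other than $y$ by $O(\log n)$ dyadic intervals whose wedges do not contain the column rail. For two columns using the same interval, neither is inside the other's wedge. By the exchange used in Case~1 of Lemma~\ref{charge}, their difference on any subinterval lies between its values at the ends. So the difference is monotone. Sorting the columns of each interval by $\psi$ thus gives a Monge matrix. Hence we can compute single-source distances in a union of modules, among their open ports, in time near-linear in the number of these ports.

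Let $\kappa=\max\{3,\min(q,n/q)\}$. Call a piece \emph{large} if it is the root, or if it or a descendant has more than $\kappa$ open ports. By Lemma~\ref{dec}, there are $\tO(n/\kappa^2)$ large pieces. Their children that are not large partition the graph, and we call these the \emph{regions}.

To search from $s$ to $t$, we \emph{open} a region containing one of them. That is, we replace it by the single vertices $s$ or $t$ and the modules hanging off their paths in the hierarchy. These have $O(\beta\kappa)$ open ports.

\emph{Case $q\ge\sqrt n$.} Maintain only the regions and their descendants. An update costs $O(\kappa n^\eps)$ by \eqref{total}. A query opens the regions of $s$ and $t$ and searches all regions, which have $\tO(\beta n/\kappa)$ open ports.

\emph{Case $q<\sqrt n$.} Maintain all pieces. In addition, for each child $R$ of a large piece $R^+$, maintain every component of $G-R$ as a module. Such a component has one hole. It is a union of siblings of $R$ and components of $G-R^+$, so it has $O(\beta)$ parts, and the nesting depth stays constant. By Lemma~\ref{dec} and the Cauchy--Schwarz inequality, these modules have $\sum k_M=\beta^{O(1)}\tO(n/\kappa)$. An update therefore costs $O(n^{1+\eps}/q)$.

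For a query, open the region $R$ containing $s$, and search it together with the components of $G-R$. This involves $O(\beta\kappa)$ ports. It gives $d_G(s,t)$ if $t\in R$. Otherwise $t$ lies in a component $C$, and we return
\[\min_x\ \big(d_G(s,x)+d_C(x,t)\big)\]
over the at most $\kappa$ open ports $x$ of $C$. The first terms come from the search, and the second terms are $\kappa$ module queries. By \eqref{total}, the amortized query time is $O(qn^\eps)$.
\end{proof}

\end{document}
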